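\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\medp}{\textsc{Max EDP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bx}{\bar{x}}
\newcommand{\eps}{\varepsilon}

\title{Maximum Edge-Disjoint Paths with Congestion 3:\\
An Integrality Gap Polylogarithmic in the Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the multicommodity flow relaxation of the maximum edge-disjoint paths problem in undirected capacitated graphs of treewidth $k$. Chekuri, Naves and Shepherd proved that its integrality gap is $2^{O(k)}$, and Ene, Mnich, Pilipczuk and Risteski lowered this to $O(k^3)$. Without congestion the gap is $\Omega(k)$. With constant congestion the known lower bound is only $\log^{\Omega(1)}k$, while the known polylogarithmic upper bounds depend on the size of the instance.

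We show that with congestion $3$ the gap is $\log^{O(1)}k$, independently of the number of nodes, the number of demands and the capacities. Up to the exponent, this cannot be improved with any constant congestion. For fixed $k$, the routing can be found in randomized polynomial time. The main tool is an integral sparsifier for $p$ nodes in an arbitrary graph. It has no Steiner nodes, embeds with congestion $3$, and has quality $\log^{O(1)}p$ up to an additive error $p^{O(1)}$, however large the degrees of the $p$ nodes are.
\end{abstract}

\section{Introduction}

An instance of the \emph{maximum edge-disjoint paths} problem (\medp) consists of an undirected graph $G=(V,E)$ with integer capacities $c_e$ and a list of node pairs $s_it_i$, called \emph{demands}. A set of demands is \emph{routable with congestion $\beta$} if each of them can be given one path between its ends so that every edge $e$ lies on at most $\beta c_e$ paths. We seek a largest routable set. Writing $\mathcal P_i$ for the set of $s_it_i$-paths, the flow relaxation is
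\[
\max \sum_i x_i\quad\text{subject to}\quad
x_i=\sum_{P\in\mathcal P_i}x_P\le 1\ \ (\forall i),\qquad
\sum_{P\ni e}x_P\le c_e\ \ (\forall e),\qquad x\ge 0 .
\]
Its \emph{integrality gap with congestion $\beta$} is the worst ratio between the optimum of this LP and the largest number of demands routable with congestion $\beta$.

On $n$-node graphs the gap with congestion $1$ is $\Omega(\sqrt n)$, because of a grid-like example \cite{GVY}. A little congestion changes this completely. Chuzhoy \cite{Chu12} obtained a polylogarithmic gap with congestion $14$, and Chuzhoy and Li \cite{CL} did so with congestion $2$. For every constant congestion the gap is still $\log^{\Omega(1)}n$ \cite{ACGKTZ}.

One would like to replace $n$ in these bounds by the treewidth $k$. Chekuri, Khanna and Shepherd \cite{CKS09} proved a bound of $O(k\log k\log n)$. Chekuri, Naves and Shepherd \cite{CNS} gave the first bound that depends on $k$ alone, namely $2^{O(k)}$, and Ene, Mnich, Pilipczuk and Risteski \cite{EMPR} improved it to $O(k^3)$. These three results use no congestion, and the grid example shows that such results cannot go below $\Omega(k)$. As observed in \cite{CNS}, for larger constant congestion the known lower bound is only $\log^{\Omega(1)}k$. We show that from congestion $3$ on, this is the right order of growth.

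\begin{theorem}\label{thm:tw}
In graphs of treewidth at most $k$, the integrality gap of the flow LP for \medp\ with congestion $3$ is $\log^{O(1)}k$. Moreover, a randomized algorithm running in time $n^{O(k^3)}$, where $n$ is the size of the instance, routes in expectation a $1/\log^{O(1)}k$ fraction of the LP optimum with congestion $3$.
\end{theorem}

A basic step in \cite{CNS,EMPR} rounds a flow that passes through a set of $p$ nodes, at a loss of $O(p)$. We improve this step as well, in arbitrary graphs.

\begin{theorem}\label{thm:apex}
Suppose that every path of a fractional solution of value $\mu$ meets a fixed set of $p$ nodes. Then $\mu/\log^{O(1)}p$ demands are routable with congestion $3$.
\end{theorem}

For example, if a class of graphs has gap $\alpha$ with congestion $\beta\ge3$, then adding $p$ apex nodes gives gap $O(\alpha)+\log^{O(1)}p$ with the same congestion. We do not know whether either theorem holds with congestion $2$; see Section~\ref{sec:open}.

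\paragraph{Technical ideas and related work:}
The proofs in \cite{CNS,EMPR} use induction on the width of a tree decomposition. We avoid this induction. Given a flow of value $\mu$, we cut the decomposition once, into pieces that have $O(k)$ boundary nodes and whose terminals carry at most $k^{O(1)}$ flow each. There are only about $\mu/k^{O(1)}$ pieces. Flow that stays inside a piece has small value and is rounded by \cite{CL}. For the remaining flow we replace each piece by a sparsifier on its boundary, as in the base case of \cite{CNS}. Since there are few pieces, we can afford to lose a polynomial number of paths in each one, no matter how many pieces a path visits.

Most of the work lies in the sparsifier. The one in \cite{CNS} has quality $p^2$ for $p$ boundary nodes. The integral sparsifier of \cite{Chu12} and the integral concurrent flows of \cite{CCEL} lose factors that grow with the total degree of the terminals or with $n$. We cannot afford that, because the flow passing through a piece is not bounded in terms of $k$.

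We build the sparsifier in rounds. Each round finds well-linked clusters whose boundary edges can be routed to the $p$ nodes. This is in the spirit of well-linked and hierarchical decompositions \cite{CKS05,Racke,GRST}. In each cluster we play the cut-matching game \cite{KRV}, with the entropy analysis of \cite{KKOV}, along a path-of-sets system, as in \cite{CC15,CC16}. The game is played on the $p$ nodes, so it lasts $O(\log p)$ moves, and Chuzhoy's construction \cite{Chu16} of the system loses nothing that depends on the degrees. Finally, we arrange that paths from different rounds interfere in only $O(\log p)$ ways each, so that one extra unit of congestion serves all rounds at once.

\section{Preliminaries}

Logarithms are to base $2$, and $k,p\ge2$. After capping the capacities at the number of demands, we replace every edge by parallel edges of capacity $1$. We also move each end of each demand to a new leaf, and call these leaves \emph{terminals}. Treewidth at most $k$ is preserved. A fractional solution $\bx$ has value $\sum_i x_i$, and the \emph{marginal} of a terminal $v\in\{s_i,t_i\}$ is $x(v)=x_i$. We use walks freely, counting their edges with multiplicity, since a walk can be shortened to a path.

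We write $\delta(X)$ for the set of edges leaving $X$, and $e(X,X')$ for the number of edges between disjoint sets $X,X'$. For a weight function $w$ we write $w(X)=\sum_{v\in X}w(v)$.

Let $Z$ be a set of nodes, called \emph{hubs}. For $A\subseteq Z$ put
\[
\lambda(A)=\min\{|\delta(X)| : X\cap Z=A\}.
\]
A collection of \emph{sources} (nodes, possibly repeated) is \emph{linked to $Z$} if there are edge-disjoint paths to $Z$, one from each source. By Menger's theorem, this holds exactly when every $X\subseteq V\setminus Z$ contains at most $|\delta(X)|$ sources. The linked subcollections of any collection are the independent sets of a matroid (a gammoid).

\subsection{Results used as black boxes}

\begin{theorem}[\cite{CL}]\label{thm:CL}
For an instance with $q$ demands in any graph, a randomized polynomial-time algorithm routes a $1/\log^{O(1)}(q+2)$ fraction of the LP optimum with congestion $2$.
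\end{theorem}

\begin{theorem}[\cite{AR,LLR}]\label{thm:flowcut}
Let $H$ and $D$ be multigraphs on the same set of at most $p$ nodes, and suppose $|\delta_D(A)|\le\sigma|\delta_H(A)|$ for all $A$. Then one unit of flow for each edge of $D$ can be routed fractionally in $H$ with congestion $O(\sigma\log p)$.
\end{theorem}

\begin{theorem}[\cite{Haxell}]\label{thm:haxell}
If the nodes of a graph of maximum degree at most $\Delta\ge 1$ are partitioned into classes of size at least $2\Delta$, then some independent set contains one node from each class.
\end{theorem}

A set of nodes is \emph{node-well-linked} if any two disjoint subsets of it, of the same size $m$, are joined by $m$ node-disjoint paths.

\begin{theorem}[{\cite[Corollary 3.2]{Chu16}}]\label{thm:pos}
There is a constant $c_0$ with the following property. Let $G$ have maximum degree at most $3$ and let $T$ be a node-well-linked set of leaves. Let $\kappa\ge2$ be an integer and $\ell\ge2$ a power of $2$, with $|T|\ge c_0\kappa\ell^{17}$. Then there are disjoint node sets $V_1,\dots,V_\ell$ and subsets $T_j\subseteq V_j$ of size $\kappa$ such that:
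\begin{itemize}
\item $T_1\subseteq T$, and each $T_j$ is node-well-linked in $G[V_j]$;
\item there are $\kappa$ node-disjoint paths, called \emph{strands}, each of which starts in $T_1$ and contains one node of every $T_j$.
\end{itemize}
\end{theorem}

In the terminology of \cite{Chu16}, two halves of $T$ yield a perfect path-of-sets system of length $\ell$ and width $\kappa$ whose anchors lie in $T$. The strands are obtained by concatenating the linkages through its sets with the paths between consecutive sets.

\subsection{Cutting a tree decomposition}

A \emph{$p$-division} of $G$ is a partition of its edges into subgraphs $G_1,\dots,G_N$, called \emph{territories}, together with a set $Z$ of non-terminal nodes. We require that every node lying in two territories belongs to $Z$, and that $Z_j=Z\cap V(G_j)$ has at most $p$ nodes for each $j$. A path with no inner node in $Z$ lies in one territory.

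\begin{lemma}\label{lem:division}
Let $G$ have treewidth at most $k$, let $\bx$ have value $\mu$, and let $\Lambda\ge2$. There is a $3(k+1)$-division with $N\le 8\mu/\Lambda+1$ in which the terminals of each territory have total marginal at most $\Lambda$.
\end{lemma}

\begin{proof}
Take a rooted tree decomposition of width at most $k$ in which every tree node has at most two children and every edge of $G$ is assigned to a leaf of its own, whose bag contains both ends. The leaf of the edge at a terminal $v$ has weight $x(v)$. All other tree nodes have weight $0$.

Partition the tree from the bottom up. At each tree node, merge the node with the unfinished parts of its children. Finish this part if its weight is at least $\Lambda/2$, if two finished parts hang from it, or if it contains the root. Every part has weight at most $\Lambda$ and at most two child parts. At most $4\mu/\Lambda$ parts have weight at least $\Lambda/2$. Every other part, except perhaps the root part, has two child parts. Hence there are at most $8\mu/\Lambda+1$ parts.

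The edges assigned to a part form a territory. Let $Z$ consist of the nodes that lie in two territories. At most three tree edges leave a part, and a node of $Z_j$ belongs to both bags of one of them. So $|Z_j|\le3(k+1)$.
\end{proof}

\section{Technical Ingredients}

\subsection{Solutions of small value}

\begin{lemma}\label{lem:small}
In any graph, a fractional solution of value $\mu$ can be rounded to route $\mu/\log^{O(1)}(\mu+2)$ demands with congestion $2$.
\end{lemma}

\begin{proof}
We may treat the components separately, so assume that $G$ is connected. We use the standard clustering of terminals along a spanning tree (see the proof of Lemma~3.1 in \cite{CNS}). It gives at most $2\mu+1$ edge-disjoint subtrees, and assigns every terminal to a subtree containing it, so that each subtree receives total marginal at most $2$.

For each pair of subtrees, possibly equal, that is joined by a demand, choose one such demand as a representative. Extend every flow path inside its two subtrees so that it serves the representative. Each edge now carries at most $3$, and each representative receives at most $2$. Dividing by $3$ gives a solution of value $\mu/3$ with at most $(2\mu+1)^2$ demands. Apply Theorem~\ref{thm:CL}.
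\end{proof}

\subsection{Linking terminals to hubs}

To \emph{sample} $\bx$ means the following. Independently for each demand $i$, draw $P\in\mathcal P_i$ with probability $x_P$, and draw nothing with probability $1-x_i$.

\begin{lemma}\label{lem:select}
Let $Z$ contain no terminal and meet every path of a solution $\bx$ of value $\mu$. After sampling $\bx$, we can find in polynomial time
\begin{itemize}
\item a set $I$ of demands, each with a drawn path, whose $2|I|$ terminals are linked to $Z$, and
\item a set $I'$ of demands routed on edge-disjoint paths,
\end{itemize}
such that $\E\big[4|I|+|I'|\big]\ge\mu$.
\end{lemma}

\begin{proof}
Consider the matroid of the sets of terminals linked to $Z$. Follow each flow path from both ends until it reaches $Z$. This gives a feasible flow in which each terminal $v$ sends $x(v)\le1$ to $Z$. By integrality of flows, $x(U)\le\operatorname{rank}(U)$ for every set $U$ of terminals.

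Scan the demands in order, starting from $I=\emptyset$. Call $i$ \emph{blocked} if adding $s_i$ and $t_i$ to the terminals of the current $I$ gives a dependent set. If $i$ is not blocked and has a drawn path, add it to $I$. Whether $i$ is blocked depends only on earlier demands, so
\[
\mu=\E|I|+\E\sum_{i\text{ blocked}}x_i .
\]
Let $J$ be the set of terminals of the final $I$. The blocked demands with a terminal in the span of $J$ have total value at most $2|I|$. For any other blocked demand, $J+s_i$ and $J+t_i$ are independent, but $J+s_i+t_i$ is not. Among these demands choose a maximal set $I'$ for which $J\cup\{s_i:i\in I'\}$ is independent. This set spans both terminals of all these demands, so their total value is at most $(2|I|+|I'|)/2$. The claimed inequality follows.

It remains to route $I'$. On subsets of $V\setminus Z$, the function $f(X)=|\delta(X)|-|J\cap X|$ is submodular and nonnegative. Let $X_0$ be the largest set with $f(X_0)=0$. Fix $i\in I'$. Every set containing $s_i$ or $t_i$ has $f\ge1$, and some set $X_i$ containing both has $f(X_i)=1$. By submodularity we may assume $X_i\supseteq X_0$.

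For distinct $i,l\in I'$ we have $f(X_i\cup X_l)\ge2$, since $J+s_i+s_l$ is independent. Thus $f(X_i\cap X_l)=0$, and the sets $X_i\setminus X_0$ are pairwise disjoint. Suppose that $X_i\setminus X_0$ splits into $U\ni s_i$ and $U'\ni t_i$ with $e(U,U')=0$. Then
\[
2\le f(X_0\cup U)+f(X_0\cup U')=f(X_0)+f(X_i)=1,
\]
a contradiction. So $i$ can be routed inside $X_i\setminus X_0$.
\end{proof}

\subsection{A cut-matching game with budgets}

Let $Y$ be a set of at most $p$ nodes with positive integer \emph{budgets} $a(z)$. We build a multigraph $H$ on $Y$, initially without edges. In a \emph{move} we name a set $S\subseteq Y$ and integers $0\le d(z)\le a(z)$ with $d(S)=d(Y\setminus S)$. An adversary then adds edges between $S$ and $Y\setminus S$, exactly $d(z)$ of them at each $z$. The next lemma adapts the strategy of \cite{KKOV}.

\begin{lemma}\label{lem:game}
In at most $r=\lfloor16\ln p\rfloor+1$ moves we can ensure that
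\[
|\delta_H(A)|\ge\tfrac1{24}\min\{a(A),a(Y\setminus A)\}\qquad\text{for all }A\subseteq Y .
\]
\end{lemma}

\begin{proof}
Put $a=a(Y)$. Before each move, choose an inclusion-maximal set $U$, possibly empty, with $a(U)\le3a/4$ and $|\delta_H(U)|\le a(U)/8$.

If $a(U)<a/4$, we play $S=U$, with $d(z)=a(z)$ on $U$, and stop. To check the bound, complement $A$ if necessary so that $a(A\setminus U)\le a/2$. By the maximality of $U$, at least $a(A\setminus U)/8$ old edges join $A\setminus U$ to $Y\setminus(A\cup U)$. At least $a(A\cap U)-a(A\setminus U)$ new edges leave $A$. One of these two numbers is at least $a(A)/24$.

Otherwise we play the lighter side $S$ of the cut defined by $U$, with $d(z)=a(z)$ on $S$. Then $a(S)\ge a/4$ and $|\delta_H(S)|\le a(S)/2$. We show that there are at most $16\ln p$ such moves.

Keep a probability distribution $\pi_u$ on $Y$ for each $u\in Y$, initially concentrated on $u$. After a move, replace $\pi_u$ by
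\[
\Big(1-\frac{d(u)}{a(u)}\Big)\pi_u+\frac1{a(u)}\sum_{\text{new edges }uv}\frac{\pi_u+\pi_v}{2}.
\]
Think of $a(u)\pi_u(y)$ as the mass that started at $y$ and now lies at $u$. When an edge is added, it carries mass $1/2$ in each direction. So before the move, both $\sum_{u\in S}a(u)\pi_u(Y\setminus S)$ and $\sum_{v\notin S}a(v)\pi_v(S)$ are at most $|\delta_H(S)|/2$. Summing over the $a(S)$ new edges $uv$, with $u\in S$, we get
\[
\sum_{uv}\big(\pi_u(S)-\pi_v(S)\big)\ge a(S)-|\delta_H(S)|\ge a(S)/2 .
\]
Let $h$ denote entropy with natural logarithms. By concavity, Pinsker's inequality and Cauchy--Schwarz, the move increases $\sum_u a(u)h(\pi_u)$ by at least
\[
\sum_{uv}\Big(2h\big(\tfrac{\pi_u+\pi_v}2\big)-h(\pi_u)-h(\pi_v)\Big)
\ge\sum_{uv}\big(\pi_u(S)-\pi_v(S)\big)^2\ge\frac{a(S)}4\ge\frac a{16}.
\]
The sum $\sum_u a(u)h(\pi_u)$ always lies between $0$ and $a\ln p$.
\end{proof}

\subsection{Routing an expander on well-linked hubs}

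A walk between two hubs \emph{crosses} $A$ if exactly one of its ends is in $A$.

\begin{lemma}\label{lem:expander}
There is a constant $c_1\ge1$ with the following property. Let $Y$ be a set of at most $p$ nodes of a graph $K$, with weights $w$. Suppose that for some $0<\alpha\le1$,
\[
|\delta_K(X)|\ge\alpha\min\{w(Y\cap X),w(Y\setminus X)\}\qquad\text{for all }X\subseteq V(K).
\]
Put $\eps=\alpha/(c_1\log^{18}p)$, and suppose $\eps w(z)\ge1$ for all $z\in Y$. Then there is a family of walks between nodes of $Y$, with congestion $2$, such that every $A\subseteq Y$ is crossed by at least $\frac{\eps}{48}\min\{w(A),w(Y\setminus A)\}$ of them.
\end{lemma}

\begin{proof}
Attach $\lfloor\alpha w(z)\rfloor$ new leaves to each $z\in Y$, and let $T$ be the set of these leaves. By the hypothesis and Menger's theorem, any two disjoint subsets of $T$ of equal size are matched by edge-disjoint paths.

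We first pass to a graph $K'$ of maximum degree $3$. Replace each node $v$ of $K$ by disjoint paths $R_{v,e}$, one for each edge $e$ at $v$. Each of these paths has one node for each edge at $v$. Attach $e$ to the node for $e$ on $R_{v,e}$. For $e\ne e'$, join the node for $e'$ on $R_{v,e}$ to the node for $e$ on $R_{v,e'}$. Edge-disjoint paths lift to node-disjoint paths of $K'$, so $T$ is node-well-linked in $K'$. Conversely, walks in $K'$ project to walks in $K$ with no larger congestion.

Let $a(z)=\lfloor\eps w(z)\rfloor\ge\eps w(z)/2$, and let $r$ be as in Lemma~\ref{lem:game}. Let $\ell$ be the least power of $2$ greater than $r$. If $c_1$ is large enough, we can choose $T'\subseteq T$ with $r\,a(z)$ leaves at each $z$, and $|T|\ge c_0\kappa\ell^{17}$ holds for $\kappa=2|T'|$. Apply Theorem~\ref{thm:pos}.

Since $T_1\subseteq T$, there is a family $\mathcal Q$ of node-disjoint paths, possibly trivial, joining every node of $T'$ to $T_1$. Choose it with as few edges outside the strands as possible. Call a strand \emph{free} if no path of $\mathcal Q$ finishes at its start. At least $|T'|$ strands are free.

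A standard rerouting argument shows that free strands are disjoint from $\mathcal Q$. Otherwise, take the first node of a free strand that lies on a path of $\mathcal Q$, and divert that path there, back along the strand to its start. The discarded portion led to a different strand, so it had an edge outside the strands. This contradicts the choice of $\mathcal Q$.

Match the final nodes of $\mathcal Q$ to the starts of $|T'|$ free strands by node-disjoint paths in $K'[V_1]$. Each $\tau\in T'$ now has a walk that follows its path of $\mathcal Q$, then a path in $V_1$, and then a free strand of its own. In particular, $\tau$ has its own node in each $T_j$.

Now play the game of Lemma~\ref{lem:game}. In move $j$, take $d(z)$ unused leaves of $T'$ at each $z$. Join the nodes of $T_{j+1}$ owned by the leaves on one side to those owned by the leaves on the other side, using node-disjoint paths in $K'[V_{j+1}]$. Extend each of these paths at both ends along the walks of the two owners. The resulting walks are the adversary's reply.

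Each leaf of $T'$ is used at most once. The paths of $\mathcal Q$ and the free strands form one node-disjoint family. The paths chosen inside $V_1,V_2,\dots$ form another. Hence the congestion is at most $2$, and Lemma~\ref{lem:game} gives the bound on the cuts.
\end{proof}

\section{An Integral Sparsifier with Congestion 3}\label{sec:sparsifier}

The following theorem holds in every graph. Besides preserving the cuts between the hubs, it connects most of a given set of nodes to the hubs, within the same congestion.

\begin{theorem}\label{thm:sparsifier}
There are $Q=O(\log^{21}p)$ and $B=p^{O(1)}$, depending only on $p$, with the following property. Let $Z$ be a set of at most $p$ hubs in a graph $G$, and let $J\subseteq V\setminus Z$ be linked to $Z$. Then there are a multigraph $H$ on $Z$ and a set $J'\subseteq J$ such that:
\begin{enumerate}
\item $\lambda(A)\le Q\,|\delta_H(A)|+B$ for every $A\subseteq Z$;
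\item $|J'|\ge\frac34|J|-B$;
\item there is a path in $G$ between the ends of each edge of $H$, and a path (a \emph{link}) from each node of $J'$ to $Z$, and all these paths together have congestion at most $3$.
\end{enumerate}
\end{theorem}

The proof takes up this section. Set
\[
L=2^{10}p,\qquad \gamma=\frac1{2^{10}\log L},\qquad
\eps=\frac{\gamma/2}{c_1\log^{18}p},\qquad W=\frac L\eps,\qquad
R=\lceil\log(192W)\rceil .
\]
Thus $1/\eps=O(\log^{19}p)$ and $R=O(\log p)$.

We construct graphs $K_0=G,K_1,\dots$, all containing $Z$, and sets $J_0=J\supseteq J_1\supseteq\cdots$, with $J_j$ linked to $Z$ in $K_j$. Every edge of $K_j$ is an edge of $G$, but either of its ends may have been moved to a hub. A \emph{leg} of $K_j$ is an end of an edge that lies at a hub. Let $w_j(z)$ be the number of legs at $z$, and let $w_j=w_j(Z)$. Non-hub nodes have weight $0$. We stop as soon as $w_j\le W$. Otherwise, round $j$ proceeds as follows.

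\paragraph{Choosing the clusters:}
Call a hub \emph{heavy} if $w_j(z)\ge w_j/L$, and \emph{light} otherwise. The light hubs have total weight at most $2^{-10}w_j$. Put $\theta=1$ if $|J_j|\le w_j/8$, and $\theta=0$ otherwise.

Consider families of disjoint node sets of $K_j$, called \emph{clusters}, such that every heavy hub lies in a cluster, no light hub does, and every cluster contains a hub. Choose a family minimizing
\[
\Phi=\sum_C\Big(|\delta(C)|+\theta\,|J_j\cap C|+\gamma\,w_j(C)\log w_j(C)\Big).
\]
We record three consequences of minimality.

First, compare with the single cluster consisting of all nodes except the light hubs. Since $w_j/L\le w_j(C)\le w_j$ for every cluster,
\begin{equation}\label{eq:boundary}
\sum_C|\delta(C)|\le2^{-10}w_j+\theta|J_j|+\gamma w_j\log L=2^{-9}w_j+\theta|J_j| .
\end{equation}

Second, split a cluster $C$ into $X$ and $C\setminus X$, each containing a hub. The boundary terms of $\Phi$ grow by $2e(X,C\setminus X)$. The logarithmic terms drop by at least $\gamma$ times the smaller of the two weights. Therefore, for all $X\subseteq C$,
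\begin{equation}\label{eq:wl}
e(X,C\setminus X)\ge\tfrac\gamma2\min\{w_j(X),w_j(C\setminus X)\}.
\end{equation}

Third, remove from $C$ a set $X$ that contains no hub. This cannot decrease $\Phi$, so
\begin{equation}\label{eq:trim}
e(X,V(K_j)\setminus C)+\theta\,|J_j\cap X|\le e(X,C\setminus X)\qquad\text{for all }X\subseteq C\setminus Z .
\end{equation}

\paragraph{Passing to the next graph:}
A cluster $C$ has two kinds of sources. The \emph{boundary sources} are the ends of edges of $\delta(C)$ that lie at non-hub nodes of $C$. The other sources are the nodes of $J_j\cap C$.

If $\theta=1$, then by \eqref{eq:trim} all these sources are linked to $Z\cap C$ in $K_j[C]$. If $\theta=0$, then \eqref{eq:trim} shows this for the boundary sources. Moreover, all but $|\delta(C)|$ nodes of $J_j\cap C$ are linked inside $C$, because at most $|\delta(C)|$ of their paths in $K_j$ leave $C$. By the matroid property, some linked collection contains all boundary sources and at least $|J_j\cap C|-|\delta(C)|$ sources in total. It misses at most $2|\delta(C)|$ nodes of $J_j\cap C$, and we abandon those.

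In both cases, fix edge-disjoint \emph{linking paths} in $K_j[C]$ for the chosen sources, each stopped at its first hub. To obtain $K_{j+1}$, move each boundary source to the hub at the end of its linking path. Then delete the edges inside clusters and the non-hub nodes of clusters. Let $J_{j+1}$ consist of the nodes of $J_j$ outside all clusters. Their paths in $K_j$, stopped on reaching a cluster or a hub, link them to $Z$ in $K_{j+1}$.

The hubs of $C$ have exactly $|\delta(C)|$ legs in $K_{j+1}$, and the light hubs keep their legs. By \eqref{eq:boundary},
\begin{equation}\label{eq:decay}
w_{j+1}\le w_j/256+\theta|J_j|\le w_j/2 .
\end{equation}
In particular, the process stops.

\paragraph{Roots and tails:}
Each leg of $K_j$ has a \emph{root}, which is a leg of $K_0$. It also has a \emph{tail}, which is a walk in $G$ from its hub to the original position of that end of the edge. A leg of $K_0$ is its own root and has a trivial tail. A leg whose edge survives a round keeps its root and its tail.

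Suppose that the linking path of a source reaches a hub through a certain leg. The source inherits the root of that leg, and the tail is extended backwards along the linking path. For a boundary source, this gives the root and the tail of the new leg. For a node of $J_j$, the extended walk is its link.

Linking paths are edge-disjoint, and their edges are deleted at the end of the round. By induction:
\begin{itemize}
\item each root stays at the same hub, and belongs to at most one leg in each of an initial sequence of the graphs $K_0,K_1,\dots$; in particular $w_{j+1}(z)\le w_j(z)$;
\item distinct links have distinct roots;
\item the walk carried by a root only grows, and the walks of distinct roots are edge-disjoint.
\end{itemize}

We next count the nodes of $J$ that receive no link. Nodes are abandoned only in rounds with $\theta=0$. In such a round $w_j<8|J|$, and by \eqref{eq:decay} at most $2w_{j+1}\le w_j/128$ nodes are abandoned. Since $w_j$ at least halves in every round, the total is at most $16|J|/128=|J|/8$. When we stop, at most $W$ nodes remain in $J_j$, since they are linked to $Z$ through at most $W$ legs. So at least $\frac78|J|-W$ nodes have links.

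\paragraph{How the cuts change:}
Fix $A\subseteq Z$. Let $\lambda_j(A)$ be the value of $\lambda(A)$ in $K_j$. For a cluster $C$ of round $j$, put
\[
m_C(A)=\min\{w_j(C\cap A),\,w_j(C\setminus A)\}.
\]
We claim that
\[
\lambda_j(A)\le\lambda_{j+1}(A)+2\sum_Cm_C(A).
\]
Take an optimal cut for $A$ in $K_{j+1}$. Extend it to $K_j$ by placing the non-hub nodes of each cluster on the side that holds more of its weight, breaking ties arbitrarily. Call the hubs of the cluster on the other side \emph{minority hubs}. A cut edge inside a cluster has a leg of $K_j$ at a minority hub. Any other cut edge either is cut in $K_{j+1}$ or has a leg of $K_{j+1}$ at a minority hub. Since $w_{j+1}(z)\le w_j(z)$, the claim follows.

In the last graph $\lambda_j(A)\le W$. Summing over the clusters of all rounds gives
\begin{equation}\label{eq:cuts}
\lambda(A)\le W+2\sum_Cm_C(A).
\end{equation}

\paragraph{Paths between hubs:}
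Let $C$ be a cluster of round $j$. Its hubs satisfy $\eps w_j(z)\ge\eps w_j/L>1$. By \eqref{eq:wl}, Lemma~\ref{lem:expander} applies to $K_j[C]$ with $\alpha=\gamma/2$. Cut the resulting walks at every visit to a hub, discard the closed parts, and shorten the others to paths. We call these paths \emph{pieces}. They have congestion at most $2$, and at least $\eps m_C(A)/48$ of them cross $A$.

A piece uses exactly two legs, and we say that it \emph{holds} their roots. Together with the two tails, it gives a walk in $G$ between its two hubs. Each root is held by at most two pieces of any one round.

The number of rounds is not bounded in terms of $p$, so we limit the number of rounds in which a root is held. Discard every piece of round $j$ that holds a root still present in $K_{j+R}$, if that graph exists. By \eqref{eq:decay}, the number of pieces of round $j$ discarded is at most
\[
2w_{j+R}\le2^{1-R}w_j\le\frac{\eps}{96}\cdot\frac{w_j}L .
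\]
If $m_C(A)>0$, then $m_C(A)\ge w_j/L$, because the hubs of $C$ are heavy. So at least $\eps m_C(A)/96$ remaining pieces of $C$ cross $A$. Let $\nu(A)$ be the total number of remaining pieces that cross $A$. By \eqref{eq:cuts},
\begin{equation}\label{eq:nu}
\lambda(A)\le W+\frac{192}\eps\,\nu(A).
\end{equation}
A root is now held only in the last $R$ rounds in which it is present. Hence it is held by at most $2R$ pieces in all.

\paragraph{Using each root once:}
Two pieces \emph{conflict} if they hold a common root. Each piece conflicts with fewer than $4R$ others. For each pair of hubs, divide the pieces joining that pair into \emph{blocks} of size $128R^2$, leaving fewer than $128R^2$ unused. Divide each block into $16R$ numbered classes of size $8R$.

For each $i\le16R$, apply Theorem~\ref{thm:haxell} to the $i$th classes of all blocks. This gives $16R$ disjoint conflict-free families, each with one piece from every block. The roots of links are held at most $2R|J|$ times in total, so one of these families holds at most $|J|/8$ of them. Let $H$ have one edge for each piece of this family. Drop the links whose roots the family holds, and let $J'$ be the set of nodes that still have a link.

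We have $|J'|\ge\frac34|J|-W$ and $\nu(A)\le128R^2\big(|\delta_H(A)|+p^2\big)$. By \eqref{eq:nu}, the first two assertions of the theorem hold with
\[
Q=192\cdot128R^2/\eps,\qquad B=W+Qp^2 .
\]
Every root is used by at most one chosen piece or link. So the tails and links together use each edge of $G$ at most once. Apart from their tails, pieces use an edge only in the one round in which it lies inside a cluster, and then at most twice. The total congestion is at most $3$. This proves Theorem~\ref{thm:sparsifier}. \qed

\section{\medp\ in Graphs of Treewidth $k$}

We first round the flow that meets the hubs of a division. The additive loss is charged to the territories, so it does not depend on how many territories a path visits.

\begin{prop}\label{prop:hubs}
There are $\eta=O(\log^{22}p)$ and $B'=p^{O(1)}$ with the following property. Suppose that $G$ has a $p$-division with $N$ territories, and that $Z$ meets every path of a fractional solution of value $\mu$. Then at least $\mu/(32\eta)-B'N$ demands are routable with congestion $3$.
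\end{prop}

\begin{proof}
Sample the solution and apply Lemma~\ref{lem:select}, obtaining $I$ and $I'$. Let $P_i$ be the path drawn for $i\in I$. The terminals of $I$ in $G_j$ are linked to $Z_j$ within $G_j$. Apply Theorem~\ref{thm:sparsifier} to them in each territory, obtaining multigraphs $H_j$ and links. Let $I_1$ consist of the demands of $I$ for which both terminals have links. Then $|I_1|\ge|I|/2-BN$.

\medskip\noindent\emph{Hops.}
Cut every drawn path at the nodes of $Z$ into \emph{segments}. Each segment lies in one territory, and a path has at most $2p$ segments in any territory. For $i\in I_1$, list the hub at the end of the link of $s_i$, then the hubs on $P_i$ in order, and then the hub at the end of the link of $t_i$. Consecutive hubs in this list form a \emph{hop}. The hops correspond to the segments of $P_i$. The two hubs of a hop are joined, within one territory, by its segment and at most one link. Let $D_j$ be the multigraph on $Z_j$ formed by the hops in $G_j$.

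For $A\subseteq Z_j$, let $\lambda^j(A)$ be the value of $\lambda(A)$ in $G_j$, and fix a cut attaining it, independently of the sample. Let $n_A$ be the number of segments of drawn paths that use an edge of this cut. The links have congestion at most $3$, so
\[
|\delta_{D_j}(A)|\le3\lambda^j(A)+n_A .
\]
The variable $n_A$ is a sum of independent terms in $[0,2p]$, and its mean is at most $\lambda^j(A)$. Hence $\E\exp(n_A/2p)\le\exp(\lambda^j(A)/p)$. Put $\xi_j=\max_A\big(n_A-2\lambda^j(A)\big)$, which is nonnegative since $A=\emptyset$ is allowed. Then $\E\exp(\xi_j/2p)\le2^p$, and Jensen's inequality gives $\E\xi_j\le2p^2$. With $B_j=5B+\xi_j$, we obtain
\[
|\delta_{D_j}(A)|\le5Q\,|\delta_{H_j}(A)|+B_j\qquad\text{for all }A\subseteq Z_j .
\]

\medskip\noindent\emph{Removing the additive error.}
Suppose that $|\delta_{D_j}(A)|>10Q|\delta_{H_j}(A)|$ for some $j$ and $A$. Then $|\delta_{D_j}(A)|<2B_j$. Delete the demands that own these hops, together with all their hops, and repeat. Each such step increases the number of components of $D_j$, so there are at most $p$ steps for each $j$. The remaining set $I_2$ satisfies
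\[
|I_2|\ge|I_1|-2p\sum_jB_j .
\]
By Theorem~\ref{thm:flowcut}, its hops can be routed fractionally in the graphs $H_j$ with congestion $\eta=O(Q\log p)$, where we take $\eta\ge1$.

\medskip\noindent\emph{Rounding.}
Select each demand of $I_2$ independently with probability $1/(2\eta)$. Route each hop of a selected demand on a random path of $H_j$, chosen according to its unit flow.

Consider two hubs joined by $m\ge1$ edges of $H_j$. Let $X$ be the number of chosen paths that use one of these edges. It is a sum of independent terms in $[0,2p]$, one for each demand, and $\E X\le m/2$. So its variance is at most $pm$. Since
\[
\max\{X-m,0\}\le\frac{(X-\E X)^2}{2m},
\]
the expected excess is at most $p/2$. For each unit of excess, delete one demand that still uses this pair. In expectation at most $p^3N$ demands are deleted in all.

The remaining hops can now be routed edge-disjointly in the $H_j$. Replace the edges of the $H_j$ by their paths, and add the links. This routes the remaining demands in $G$. The congestion is at most $3$, because the territories are edge-disjoint.

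The expected size of this routing is at least $\E|I|/(4\eta)-p^{O(1)}N$. We output the larger of this routing and the routing of $I'$. Since $\E[4|I|+|I'|]\ge\mu$, the expected size of the output is at least $\mu/(32\eta)-p^{O(1)}N$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:apex}:}
Put $\Lambda=64\eta B'=p^{O(1)}$. If $\mu\le\Lambda$, use Lemma~\ref{lem:small}. Otherwise, use Proposition~\ref{prop:hubs} with $G$ as the only territory. It routes at least $\mu/(64\eta)$ demands. \qed

\paragraph{Proof of Theorem~\ref{thm:tw}:}
Let $\mu$ be the LP optimum. Put $p=3(k+1)$ and $\Lambda=1152\,\eta B'=k^{O(1)}$. If $\mu\le\Lambda$, use Lemma~\ref{lem:small}. Otherwise, Lemma~\ref{lem:division} gives a $p$-division with $N\le9\mu/\Lambda$. There are two cases.
\begin{itemize}
\item At least half of the flow is on paths that avoid $Z$. Each such path lies in one territory, and the flow of this kind in any territory has value at most $\Lambda$. Apply Lemma~\ref{lem:small} in each territory. This routes $\mu/\log^{O(1)}k$ demands with congestion $2$.
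\item At least half of the flow is on paths that meet $Z$. Apply Proposition~\ref{prop:hubs} to this flow. With congestion $3$, the number of demands routed is at least
\[
\frac{\mu}{64\eta}-\frac{9B'\mu}{\Lambda}=\frac{\mu}{128\eta}.
\]
\end{itemize}
This proves the bound on the gap.

We turn to the running time. A tree decomposition can be found in time $n^{O(k)}$, and the subsets of each $Z_j$ can be enumerated. All other steps take randomized polynomial time, except for Theorem~\ref{thm:sparsifier}, whose proof is not constructive.

In a territory of treewidth at most $k$, we can search for the objects of that theorem directly. They are described by $O(p^2)$ integral single-commodity flows: one for each pair of hubs, and one from $J$ to the hubs in which each node of $J$ sends $0$ or $1$. Together these flows may put at most $3$ units on an edge. Add the hubs to every bag, and run the usual dynamic program over the decomposition. A state records the net outflow of each commodity at each node of the bag, and the number of nodes of $J$ served so far. There are $n^{O(k^3)}$ states. The program lists all attainable vectors of flow values. Theorem~\ref{thm:sparsifier} guarantees that one of them satisfies its first two assertions, and we decompose the corresponding flows into paths. \qed

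\section{Open Problems and Concluding Remarks}\label{sec:open}

Theorem~\ref{thm:tw}, together with the lower bounds of \cite{GVY,ACGKTZ}, shows that the gap is polynomial in $k$ with congestion $1$ and polylogarithmic in $k$ for every constant congestion at least $3$. We have not settled congestion $2$, where we expect a polylogarithmic bound as well. The third unit of congestion is spent only in Theorem~\ref{thm:sparsifier}, on the tails and links. The tails of later rounds must reach prescribed hubs while passing through the clusters of earlier rounds. A version of that theorem with congestion $2$ would give both of our main results with congestion $2$.

The results of \cite{CNS,EMPR} also cover $k$-sums over an arbitrary minor-closed family, with a loss that is polynomial in $k$ in \cite{EMPR}. Can that loss be made polylogarithmic with constant congestion? Our argument does not show this, because a large bag with many children need not admit a division into territories with small boundaries.

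Finally, our algorithm runs in polynomial time only for fixed $k$. Removing this restriction appears to require an efficient form of Theorem~\ref{thm:pos} whose loss does not depend on $|T|$. We have made no attempt to optimize the exponent of the logarithm.

\end{document}
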